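\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,fullpage,enumitem}
\newcommand{\II}{I\!I}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sm}[4]{\begin{psmallmatrix}#1&#2\\#3&#4\end{psmallmatrix}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Co}{Co}
\DeclareMathOperator{\mult}{mult}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\arraystretch}{1.25}

\begin{document}
\title{Generalized Kac-Moody algebras of singular weight and arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify the generalized Kac-Moody algebras of rank at least $4$ whose Weyl vector is a root and whose denominator function is an automorphic form of singular weight with zeros on rational quadratic divisors. Nothing is assumed about the lattice. There are exactly $35$ such algebras: $31$ twisted fake monster algebras and four others.
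\end{abstract}
\maketitle

\section{Introduction}
Let $L$ be an even lattice of signature $(n,2)$ with $n\geq4$. A nonconstant holomorphic automorphic form for a subgroup of finite index in $O(L)^+$ has weight at least $k=n/2-1$, the singular weight. The form is called special if its divisor is a sum of rational quadratic divisors. Holomorphic automorphic products are special, and Wang and Williams have shown in \cite{WW23} that a special form of singular weight is strongly reflective on a suitable lattice. We call a generalized Kac-Moody algebra \emph{singular} if its denominator function is a special form of singular weight. The first example is the fake monster algebra, and the problem of finding the others goes back to Borcherds (see \cite{Bor98}, Problem 16.2).

General finiteness theorems for strongly reflective forms are due to Ma \cite{Ma} and to Li and Wang \cite{LW}. The known classifications, however, prescribe the type of the lattice in advance. In squarefree level Scheithauer characterized ten algebras attached to the Mathieu group $M_{23}$ (see \cite{Sch06}), and Dittmann determined the strongly reflective forms of singular weight on lattices of squarefree level $N$ that split $\II_{1,1}\oplus\II_{1,1}(N)$ (see \cite{Dit}). Lattices that split $\II_{1,1}\oplus\II_{1,1}$ were treated by Driscoll-Spittler, Scheithauer and Wilhelm under further hypotheses (see \cite{DSW}) and in general by Sun, Wang and Williams (see \cite{SWW}).

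We make no assumption on the lattice, its level or the modular group. Instead we require the algebra to share one property with the fake monster algebra and Scheithauer's ten algebras: its Weyl vector is a root.

Every element $h$ of Conway's group $\Co_0$ gives a twisted denominator identity of the fake monster algebra (see \cite{Bor92}). If $h$ has characteristic polynomial $\prod(x^d-1)^{b_d}$ on the Leech lattice, then $\prod d^{b_d}$ is called the shape of $h$, and also the shape of the eta quotient $\eta_h=\prod\eta(d\tau)^{b_d}$.

\begin{theorem}\label{thm1}
There are exactly $35$ singular generalized Kac-Moody algebras of rank $n\geq4$ whose Weyl vector is a root. They are the twisted fake monster algebras of the $31$ shapes in Table \ref{tab1} and the four algebras of Theorem \ref{thm2}.
\end{theorem}

\begin{table}[h]
\caption{}\label{tab1}
\begin{tabular}{c|l}
$k$ & shapes\\ \hline
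$12,8,6,5$ & $1^{24}$,\quad $1^82^8$,\quad $1^63^6$,\quad $1^42^24^4$\\
$4$ & $1^82^{-8}4^8$,\quad $1^45^4$,\quad $1^22^23^26^2$\\
$3$ & $1^42^13^{-4}6^5$,\quad $1^52^{-4}3^16^4$,\quad $1^37^3$,\quad $1^22^14^18^2$\\
$2$ & $1^42^{-2}4^{-2}8^4$,\quad $1^33^{-2}9^3$,\quad $1^22^15^{-2}10^3$,\quad $1^32^{-2}5^110^2$,\quad $1^211^2$,\\
 & $1^22^{-2}3^24^26^{-2}12^2$,\quad $1^12^23^14^{-2}12^2$,\quad $1^23^{-2}4^16^212^1$,\quad $1^12^17^114^1$,\quad $1^13^15^115^1$\\
$1$ & $1^32^{-1}3^{-1}4^{-1}6^{-1}12^3$,\quad $1^23^{-1}5^{-1}15^2$,\quad $1^22^{-1}8^{-1}16^2$,\quad $1^12^16^{-1}9^{-1}18^2$,\\
 & $1^22^{-1}3^{-1}9^118^1$,\quad $1^12^14^{-1}5^{-1}10^120^1$,\quad $1^123^1$,\quad $1^13^{-1}4^16^18^{-1}24^1$,\\
 & $1^12^{-1}4^17^114^{-1}28^1$,\quad $1^13^{-1}5^{-1}6^110^115^1$
\end{tabular}
\end{table}

To describe the remaining algebras let $\cO$ be $\Z[i]$, $\Z[\omega]$ with $\omega=e^{2\pi i/3}$, or the Hurwitz order $\cH$. Write $2k$ for its rank and $\nu$ for its norm form. For a positive integer $s$ we give $K=\Z\oplus\cO\oplus\Z$ the quadratic form $Q(j,\ell,t)=s\nu(\ell)-jt$ and define
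\begin{equation}\label{eq:Phi}
\Phi=\frac1{|\cO^*|}\sum_{u,v\in\cO}\left(e^{(\nu(u),\,u\bar v,\,s\nu(v))}-e^{(s\nu(u),\,u\bar v,\,\nu(v))}\right).
\end{equation}

\begin{theorem}\label{thm2}
For the four pairs $(\cO,s)$ in Table \ref{tab2} the function $\Phi(Z)-2^k\Phi(2Z)$ is a special form of singular weight. It is the denominator function of a generalized Kac-Moody algebra whose Weyl vector is a root and whose imaginary simple roots are given by the eta quotient in the table.
\end{theorem}

\begin{table}[h]
\caption{}\label{tab2}
\begin{tabular}{c|cccc}
$(\cO,s)$ & $(\cH,3)$ & $(\Z[i],3)$ & $(\Z[i],5)$ & $(\Z[\omega],4)$\\ \hline
$N$ & $12$ & $24$ & $40$ & $24$\\
shape & $1^32^{-3}3^{-1}6^5$ & $1^13^14^{-1}6^{-2}12^3$ & $1^12^{-1}5^{-1}10^3$ & $1^22^{-2}3^{-2}6^48^112^{-2}24^1$
\end{tabular}
\end{table}

These four shapes do not occur in $\Co_0$ (see the list in \cite{Kondo}), so the algebras are not twisted fake monster algebras.

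The proof of Theorem \ref{thm1} uses the Fourier-Jacobi expansion in the direction of the Weyl vector. Every term of the first nonconstant coefficient, at every cusp where the constant coefficient $g$ vanishes, produces a reflection. These reflections force the first coefficient to be the theta series of a lattice $\Lambda$ and $g$ to be an eta quotient of some level $N$. The lattice and the level are thus recovered from the algebra. In level $1$ this resembles the way the Leech lattice is recovered in Section 3 of \cite{WW22}. As in \cite{Dit}, restrictions on the orders of a scalar-valued form at the cusps then leave finitely many cases, and here they can be listed by hand. Finally we show that $g$ determines $\Lambda$ and the real simple roots.

We remark that superalgebras, algebras of rank $3$ and algebras whose Weyl vector is not a root (such as those from elements of trace $0$ in $\Co_0$) are not classified here.

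Section 2 fixes the notation. In Sections 3 and 4 we find $\Lambda$ and $N$, and in Section 5 we list the eta quotients. The $35$ algebras are constructed in Sections 6 and 7. Section 8 completes the proof of Theorem \ref{thm1}.

\section{Denominator functions}
We write $Q(x)=(x,x)/2$, $e(x)=\exp(2\pi ix)$, $S=\sm0{-1}10$ and $T=\sm1101$. The dual of a lattice $M$ is $M'$, and $M(a)$ is $M$ with its form multiplied by $a$. A positive definite even lattice is called rootless if $Q$ does not take the value $1$.

Let $K_\Q$ be a rational quadratic space of signature $(n-1,1)$. A generalized Kac-Moody algebra $G$ of rank $n$ with Weyl vector $\rho\in K_\Q$ is given by a family of simple roots $\alpha_i\in K_\Q$. They satisfy $(\rho,\alpha_i)=-Q(\alpha_i)$ and $(\alpha_i,\alpha_j)\leq0$ for $i\neq j$, and $(\alpha_i,\alpha_j)\in Q(\alpha_i)\Z$ if $\alpha_i$ is real, i.e.\ if $Q(\alpha_i)>0$. We identify two algebras if their simple roots correspond under a similarity. The denominator function of $G$ is
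\begin{equation}\label{eq:den}
F=e^\rho\prod_{\alpha>0}(1-e^\alpha)^{\mult(\alpha)}=\sum_{w\in W}\det(w)\,w\Big(e^\rho\sum_I(-1)^{|I|}e^{\sum_{i\in I}\alpha_i}\Big),
\end{equation}
where $W$ is the Weyl group and $I$ runs over the finite sets of pairwise orthogonal imaginary simple roots (see \cite{Bor92}).

That $G$ is singular means that $F$ is the Fourier expansion at a cusp of a special form of weight $k=n/2-1$ on a lattice in $K_\Q\oplus(\II_{1,1}\otimes\Q)$. Characters and multiplier systems of finite order are allowed. The exponents of a form of singular weight are isotropic and lie in a lattice and in one half of the light cone. A rational quadratic divisor on which the form vanishes will be called a \emph{mirror}.

\begin{theorem}[\cite{WW23}, Theorem 2.1]\label{thm:WW}
A form of singular weight vanishes to first order on each mirror and changes sign under the reflection in it.
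\end{theorem}

Until the end of Section 5 we assume that $G$ is singular and that $\rho$ is a root.

\begin{lemma}
The algebra $G$ has real simple roots, and there are integers $m_j\geq0$ with $m_1>0$ such that
\begin{equation}\label{eq:sum}
F=\sum_{w\in W}\det(w)\,w(g),\qquad g=e^\rho\prod_{j=1}^\infty(1-e^{j\rho})^{m_j}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\alpha$ be an imaginary simple root. Both $\rho$ and $\rho+\alpha$ are exponents of $F$, so $Q(\rho)=0$ and $0\geq(\rho,\rho+\alpha)=-Q(\alpha)\geq0$. Hence $\alpha=j\rho$ with $j\in\Q$. The exponents of $F$ are permuted by an arithmetic subgroup of $O(K_\Q)$, so they do not lie on a line. Therefore there is a real simple root $r$, and $j=-(\alpha,r)/Q(r)$ is a positive integer. Now use \eqref{eq:den}. The number $m_1$ is the multiplicity of $\rho$.
\end{proof}

We rescale $Q$ so that its minimum on the real simple roots is $1$. Then we can write $K_\Q=\Q\oplus\Lambda_\Q\oplus\Q$ with $Q(j,\ell,t)=Q(\ell)-jt$ such that $\rho=(1,0,0)$ and $(-1,0,1)$ is simple. The space $\Lambda_\Q$ is positive definite of dimension $2k$. We call $t$ the \emph{height} of $(j,\ell,t)$. A real simple root of height $t$ has the form
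\[
r=(tQ(x)-1,tx,t),\qquad\text{so that}\qquad \rho+r=t(Q(x),x,1),
\]
and $x$ is called its \emph{centre}. The tube domain consists of the points $Z=(\tau,z,\sigma)\in\H\times\Lambda_\C\times\H$ with $\operatorname{Im}\tau\operatorname{Im}\sigma>Q(\operatorname{Im}z)$. We put $e^{(j,\ell,t)}=q^j\zeta^\ell\xi^t=e(j\tau+(\ell,z)+t\sigma)$. Then
\begin{equation}\label{eq:FJ}
F=g(\tau)+\sum_{t\geq1}\psi_t(\tau,z)\xi^t,\qquad\psi_t=\sum_{x\in\Lambda_\Q}\phi_t(x)q^{tQ(x)}\zeta^{tx},
\end{equation}
where $t$ runs over a discrete set of rational numbers. Each $\phi_t$ is supported on a lattice and periodic under a lattice, so $\psi_t$ is a linear combination of Jacobi theta series.

The space of signature $(n,2)$ consists of the pairs $(A,\ell)$ with $A=\sm\alpha\beta cd\in M_2(\Q)$ and $\ell\in\Lambda_\Q$. Its quadratic form is $\det A+Q(\ell)$, and $(A,\ell)^\perp$ has the equation
\begin{equation}\label{eq:mirror}
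(c\tau+d)\sigma-cQ(z)+(\ell,z)=\alpha\tau+\beta.
\end{equation}
A matrix $\delta\in\SL_2(\Q)$ acts by $(A,\ell)\mapsto(A\delta,\ell)$. The transform $F|\delta$ is again a special form of singular weight. It is obtained by applying the usual slash operator to $g$ and to the Jacobi forms $\psi_t$.

\section{The first Fourier-Jacobi coefficients}
\begin{lemma}\label{lem:cusp}
The function $g$ has no zeros on $\H$. Let $\delta\in\SL_2(\Q)$ and suppose that $g|\delta=Cq^a+\cdots$ with $C\neq0$ and $a>0$. Write $\psi_1|\delta=\sum_{x\in X}C_xq^{Q(x)}\zeta^x$ with all $C_x\neq0$. Then the following hold for $x\in X$.
\begin{enumerate}
\item Every component of $\{Cq^a+C_xq^{Q(x)}\zeta^x\xi=0\}$ is a mirror of $F|\delta$, and $|C_x|=|C|$.
\item $g|\delta$ is a power series in $q^a$.
\item $Q(x-y)/a$ is an integer greater than $1$ for all $y\in X$ with $y\neq x$.
\end{enumerate}
\end{lemma}
\begin{proof}
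No mirror has $c=d=0$ in \eqref{eq:mirror}, because letting $\sigma\to i\infty$ on it would give $g=0$.

The mirrors form finitely many orbits, so their primitive normal vectors $v$ have bounded norm. At a point $Z$ of $v^\perp$ the positive majorant satisfies $|v|_Z^2=(v,v)$. Let $f$ be a lattice vector with $|f|_Z\to0$. The Cauchy-Schwarz inequality shows that eventually $(v,f)=0$ for all mirrors through $Z$. If $\operatorname{Im}\sigma\to\infty$ while $(\tau,z)$ stays in a compact set, this gives $c=d=0$. So $F$ has no zeros there, and $g$ has no zeros by Hurwitz's theorem. If $\operatorname{Im}Z\to\infty$ along a ray in the open cone, it gives $c=0$, so the mirrors there are real affine hyperplanes.

Let $Y=(1,-x,Q(x)+a)$. The exponents $(j,0,0)$ and $t(Q(y),y,1)$ take the values $j$ and $t(Q(y-x)+a)$ on $Y$. Hence
\[
e^{2\pi aR}(F|\delta)(Z+iRY)\longrightarrow Cq^a+C_xq^{Q(x)}\zeta^x\xi\qquad(R\to\infty)
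\]
uniformly for $Z$ in a compact set. Since $Q$ is positive definite on $Y^\perp$, only finitely many mirrors meet the translates of this set for large $R$, and eventually they are all parallel to $Y$. So the zero set of the left side does not depend on $R$, and it equals the zero set of the limit by Hurwitz's theorem. This proves (1).

These mirrors have normal vector $r_x=(Q(x)-a,x,1)$ with $Q(r_x)=a$. By Theorem \ref{thm:WW} the product of the reflections in two neighbouring ones is a translation fixing $F|\delta$. Therefore $(\lambda,r_x)\in a\Z$ for all exponents $\lambda$. Taking $\lambda=(j,0,0)$ gives (2), and $\lambda=(Q(y),y,1)$ gives $Q(x-y)\in a\Z$. If $Q(x-y)=a$, then the reflection in $r_x$ maps $r_y$ to the vector $r_y-r_x$ of height $0$. This would be a mirror with $c=d=0$.
\end{proof}

The signs in the product \eqref{eq:sum} imply that $0<g(iy)\leq1$ and that
\begin{equation}\label{eq:pos}
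\frac{|g(\theta+iy)|}{g(iy)}\geq\left|\frac{1-e(\theta+iy)}{1-e(iy)}\right|\geq1\qquad(\theta\in\R).
\end{equation}
For $\theta\notin\Z$ the middle term tends to $\infty$ as $y\to0$.

\begin{proposition}\label{prop:lattice}
The centres of the simple roots of height $1$ form a rootless even lattice $\Lambda$ of rank $2k$, and $\psi_1=-\theta_\Lambda(\tau,z)$. There is a positive integer $N$ such that $g|S=Cq^{1/N}+\cdots$. The lattice $\Lambda'(N)$ is even and rootless, and $|C|^{-2}=\det\Lambda$.
\end{proposition}
\begin{proof}
Let $X$ be the set of these centres. Then $0\in X$, and $-\phi_1$ is the characteristic function of $X$. Let $P$ be a period lattice. By Poisson summation the coefficient of $\psi_1|S$ at $y\in P'$ is a constant times $\sum_{x\in X/P}e((x,y))$.

Since $g(iy)\leq1$, the form $g|S$ vanishes at $\infty$. We denote its order by $1/N$. By Lemma \ref{lem:cusp}(1) each of the above sums is $0$ or has the same absolute value $|X/P|$ as the sum for $y=0$. In the second case all its terms are $1$. So the Fourier transform of $\phi_1$ is a multiple of the characteristic function of $\Lambda'$, where $\Lambda$ is the lattice generated by $X$. Hence $X=\Lambda$, and the coefficients of $\psi_1|S$ have absolute value $(\det\Lambda)^{-1/2}$. By Lemma \ref{lem:cusp}(3) both $\Lambda$ and $\Lambda'(N)$ are even and rootless. Finally $N\Lambda'\subset\Lambda\subset\Lambda'$ shows that $N\in\Z$.
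\end{proof}

\section{The level}
Let $\chi$ be the character, or multiplier system, of $\theta_\Lambda$ on $\Gamma_0(N)$.

\begin{lemma}\label{lem:cong}
The form $g$ transforms with $\chi$ under $\Gamma_1(N)$, and $F/g$ is invariant under $\Gamma(M)$ for some multiple $M$ of $N$.
\end{lemma}
\begin{proof}
The function $F/g$ is invariant under a subgroup $\Gamma$ of finite index in $\SL_2(\Z)$. In particular $\theta_\Lambda(\tau,0)/g$ is a modular function. It has integral coefficients and no poles on $\H$, so it is invariant under a congruence subgroup by the unbounded denominators theorem \cite{CDT}. It is also invariant under $T$ and $ST^NS^{-1}$, which generate a subgroup of $\Gamma_1(N)$ that is dense for the congruence topology. This proves the first claim. Now each $\psi_t/g$ is invariant under $\Gamma$ and under some congruence subgroup, hence under the congruence closure of $\Gamma$.
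\end{proof}

We will use the following case of the theta transformation formula. If $\gamma=\sm**cd$ is diagonal modulo a sufficiently divisible integer depending on $t$, and $d>0$, then
\begin{equation}\label{eq:const}
\text{the constant term of $\psi_t|\gamma$ is $\chi(\gamma)\left(\tfrac{t^{2k}}d\right)$ times that of $\psi_t$.}
\end{equation}
The same holds with $\psi_t|S$ in place of $\psi_t$. The constant terms of $g|\delta$ and of the $\psi_t|\delta$ are the Fourier coefficients of the modular form
\[
F_\delta(\sigma)=\lim_{\tau\to i\infty}(F|\delta)(\tau,0,\sigma)
\]
of weight $k$. The reflection in $(-1,0,1)$ exchanges $\tau$ and $\sigma$, so $F_1=-g$.

\begin{proposition}
The weight $k$ is an integer.
\end{proposition}
\begin{proof}
Suppose not. Let $t$ be a positive integer in which some prime $p\nmid2M$ occurs to an odd power. We can apply \eqref{eq:const} to a matrix $\gamma\in\Gamma(M)$ with $\left(\frac td\right)=-1$. By Lemma \ref{lem:cong} the coefficient of $g$ at $q^t$ vanishes. So $g$ is supported on finitely many square classes. By a theorem of Vign\'eras (see \cite{Vig} and \cite{Bru}) such a form has weight $1/2$ or $3/2$ and is a sum of unary theta series. As $n\geq4$, we find that $k=3/2$ and that $g=\sum g_t$ is a cusp form. Here $t$ is squarefree and $g_t=\sum_r\lambda_t(r)rq^{tr^2}$ with $\lambda_t$ odd and periodic. Since $g=q-m_1q^2+\cdots$, both $g_1$ and $g_2$ are nonzero.

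Consider any two cusps $\delta\infty$ and $\delta0$, where $\delta\in\SL_2(\Q)$. Let $a$ and $a'$ be the orders of $g|\delta$ and $g|\delta S$. The square class of the exponents of $g_t$ is preserved by $\delta$. So by Lemma \ref{lem:cusp}(2) one of $g_1|\delta$ and $g_2|\delta$ equals $\sum_{r\in\Z}\lambda(r)rq^{at_0r^2}$ with $t_0$ even and squarefree. Its transform under $S$ has the exponents $y^2/4at_0$, where $y$ runs over the support of the Fourier transform of $\lambda$. Since $\lambda$ is odd, this support contains a coset $u/P+\Z$ with $(u,P)=1$ and $P\geq3$. All these exponents lie in $a'\Z$, so
\[
1/aa'\geq4t_0P^2\geq72.
\]
Hence the horodiscs $\delta\{\operatorname{Im}\tau>1/(a\sqrt{72})\}$ are pairwise disjoint. Their images in $\Gamma_1(N)\backslash\H$ have total area $\sqrt{72}$ times the number of zeros of $g$. By the valence formula this is $\sqrt{72}\,k/4\pi$ times the area of $\Gamma_1(N)\backslash\H$. But $3\sqrt{72}>8\pi$.
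\end{proof}

\begin{proposition}\label{prop:eta}
We have $g\in M_k(\Gamma_0(N),\chi)$ and $g=\prod_{d\mid N}\eta(d\tau)^{b_d}$ with $b_d\in\Z$. Moreover $\det\Lambda=\prod d^{b_d}$.
\end{proposition}
\begin{proof}
Let $\gamma\in\SL_2(\Z)$ be diagonal modulo $M$ and let $\delta$ be $1$ or $S$. The form $F|\delta\gamma$ only depends on $\gamma$ modulo $M$, so \eqref{eq:const} applies for every $t$. Thus $F_{\delta\gamma}-\chi(\gamma)F_\delta$ is constant, and it vanishes because $k>0$. In particular $g|\gamma$ and $g|S\gamma$ vanish at $\infty$.

By Lemma \ref{lem:cusp} the form $F|\gamma$ has a mirror $\sigma=a\tau+\theta$, where the positive integer $a$ is the order of $g|\gamma$. The reflection in this mirror gives
\[
(g|\gamma)(\tau)=-F_\gamma(a\tau+\theta)=\chi(\gamma)g(a\tau+\theta).
\]
The matrix $S^{-1}\gamma S$ is also diagonal modulo $M$, so $g|\gamma S$ is a series in $q^{1/N}$ without constant term. Hence $g(\theta+iay)=O(g(iy))$ as $y\to0$. Since $g(iy)$ is asymptotic to a multiple of $y^{-k}e^{-2\pi/Ny}$, inequality \eqref{eq:pos} forces $a=1$ and $\theta\in\Z$. So $g|\gamma=\chi(\gamma)g$. These $\gamma$ and $\Gamma_1(N)$ generate $\Gamma_0(N)$.

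A form for $\Gamma_0(N)$ with integral coefficients and no zeros on $\H$ is a multiple of an eta quotient of level $N$ (see \cite{RW}). We apply this to $g^2$. The $b_d$ are integers because $m_j=\sum_{d\mid(j,N)}b_d$. The last claim follows from Proposition \ref{prop:lattice}.
\end{proof}

\section{Eta quotients}
For $c\mid N$ the cusp $1/c$ of $\Gamma_0(N)$ has width $w_c=N/(c^2,N)$. The order of $g$ in the local parameter at this cusp is
\begin{equation}\label{eq:ord}
o_c=\frac{w_c}{24}\sum_{d\mid N}\frac{(c,d)^2}db_d\geq0 .
\end{equation}
These numbers determine $g$. They satisfy the valence formula
\begin{equation}\label{eq:val}
\sum_{c\mid N}\varphi\big((c,N/c)\big)o_c=\frac{kN}{12}\prod_{p\mid N}\Big(1+\frac1p\Big)
\end{equation}
and the following conditions.
\begin{enumerate}[label=\Alph*.]
\item \emph{We have $o_1=o_N=1$, and $o_c<1$ if $c>1$ and $c^2\mid N$.} The second statement follows from \eqref{eq:pos} with $\theta=1/c$.
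\item \emph{We have $o_c\in\Z$ if the conductor of $\chi$ divides $N/(c,N/c)$, and $o_c\in\frac12+\Z$ otherwise.} Indeed, $e(o_c)$ is the value of the quadratic character $\chi$ at $1+cw_c$. In the second case the cusp is called irregular. For $N=4u$ with $u$ odd, either no cusp is irregular or those with $2\,\|\,c$ are. For $N=8u$ the same holds for the cusps with $2\,\|\,c$ or $4\,\|\,c$.
\item \emph{If $o_c\neq0$, then every prime in the numerator of $o_c$ divides $(c,N/c)$. In particular $o_c\in\{0,1\}$ if $(c,N/c)=1$.}

To see this let $U$ be the stabilizer of $g$ in $\SL_2$ of the finite adeles. It is normalized by the closure of $\Gamma_0(N)$. Let $\delta=\sm10c1$. By Lemma \ref{lem:cusp}(2) the group $U$ contains $\delta T^{w_c/o_c}\delta^{-1}$, and hence each $p$-component of this element. Suppose that $p$ divides the numerator of $o_c$. If $p\nmid N/c$, then $\delta$ lies in the $p$-adic closure of $\Gamma_0(N)$. So $U$ contains the $p$-component of $T^{1/p}$, and therefore $T^{1/p}$ itself. If $p\nmid c$, then the cusp is $p$-adically equivalent to $0$, and we get $ST^{N/p}S^{-1}\in U$ in the same way. Both contradict $o_1=o_N=1$.
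\end{enumerate}

The matrix in \eqref{eq:ord} is a tensor product over the prime powers $p^e\,\|\,N$. Inverting it shows that $(m_d)_{d\mid N}$ is $24$ times the image of $(o_c)_{c\mid N}$ under a tensor product of linear maps. For the prime powers that we need, these maps send $(x_0,\dots,x_e)$ to the following vectors.
\[
\begin{array}{c|l}
p & \big((px_0-x_1)/(p^2-1),\ (x_0+x_1)/(p+1)\big)\\
4 & \frac16(2x_0-2x_1,\ x_0+3x_1-x_2,\ x_0+x_1+x_2)\\
8 & \frac1{12}(2x_0-2x_1,\ x_0+3x_1-2x_2,\ x_0+x_1+3x_2-x_3,\ \dots)\\
16 & \frac1{24}(2x_0-2x_1,\ x_0+3x_1-4x_2,\ x_0+x_1+6x_2-2x_3,\ \dots)\\
32 & \frac1{48}(2x_0-2x_1,\ x_0+3x_1-4x_2,\ \dots)\\
9 & \frac1{24}(3x_0-3x_1,\ 2x_0+7x_1-x_2,\ 2x_0+4x_1+2x_2)
\end{array}
\]

\begin{proposition}\label{prop:list}
The shape of $g$ is one of the $35$ shapes in Tables \ref{tab1} and \ref{tab2}.
\end{proposition}
\begin{proof}
The equation $o_1=1$ says that $\sum_{j=1}^Nm_j=24$. Since $m_j=m_1\geq1$ for $(j,N)=1$ and $m_N=2k\geq2$, we have $\varphi(N)\leq22$. For even $N$ the inequality $o_2\geq0$ says that the odd $j$ contribute at most $16$ to this sum, so $\varphi(N)\leq16$. We go through the resulting levels, using that $k$ and the $m_d$ are nonnegative integers.

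\emph{Squarefree $N$.} All $o_c$ are $0$ or $1$. If $N=1$, then $g=\eta^{24}$. If $N$ is prime, then $k=24/(N+1)$, which gives six shapes. If $N=pp'$, then
\[
m_1=\frac{24(N+1-p'o_p-po_{p'})}{(p^2-1)(p'^2-1)}.
\]
This and \eqref{eq:val} exclude $N=21,22,26,33,34$ and leave four, two, one and two shapes for $N=6,10,14,15$. One of these is $1^72^{-5}3^{-5}6^7$. It would give $\det\Lambda=36$, but a lattice of rank $4$ and minimal norm at least $4$ has determinant at least $64$ (see \cite{CS}, Chapter 1). For $N=30$ exactly two of the $o_c$ vanish by \eqref{eq:val}, and
\[
24m_1=29-15o_2-10o_3-6o_5+5o_6+3o_{10}+2o_{15}
\]
shows that they are $o_3$ and $o_5$. For $N=42$ all $o_c$ are $1$, so $m_1=1/4$. We obtain $16$ shapes.

\emph{Higher prime powers.} For $N=4$ we have $o_2=0$ or $1/2$. For $N=8$ either $o_2=o_4=1/2$, or $o_2=0$ and then $m_2=2-4o_4$ gives $o_4=0$. For $N=16$ we have $o_2=0$, and $m_2=1-4o_4$ and $m_4=1+6o_4-2o_8$ give $o_4=o_8=0$. For $N=32$ the number $m_2=(1-4o_4)/2$ is not an integer. For $N=9$ we have $o_3=0$. For $N=25$ and $27$ we get $k=4/5$ and $k=(2+2o_9)/3$, and the latter is not an integer by C. We obtain $6$ shapes.

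From now on let $A_c=o_c-o_{2c}$. If $4\,\|\,N$, let $B_c=o_c+3o_{2c}-o_{4c}$.

\emph{$N=4p$ with $p=3,5,7$.} Here
\[
m_1=\frac{8(pA_1-A_p)}{p^2-1},\qquad m_p=\frac{8(A_1+A_p)}{p+1},\qquad m_2=\frac{4(pB_1-B_p)}{p^2-1}.
\]
Suppose $o_2=o_{2p}=1/2$. Then $m_1\geq1$ excludes $p=7$, and \eqref{eq:val} gives $o_3+o_4=1$ for $p=3$ and $o_4=o_5=0$ for $p=5$. Otherwise $o_2=0$ and $|A_p|\leq1$. Then $(o_p,o_{2p})$ is $(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$ or $(1,2)$. The conditions on $m_1$ and $m_2$ leave $(o_p,o_{2p},o_4)=(0,0,0)$, $(1,0,1)$, $(1,1,0)$ for $p=3$, nothing for $p=5$, and $(1,0,1)$ for $p=7$. We obtain $7$ shapes.

\emph{$N=8p$ with $p=3,5$.} If there are irregular cusps, then \eqref{eq:val} gives $o_3=o_8=0$ for $p=3$. For $p=5$ it gives $o_5=o_8=1$, so $m_1=1/3$. If there are none, then $o_2=0$, and $(p-1)m_2+m_{2p}=2-4o_4$ gives $o_4=0$. Put $B=o_p+3o_{2p}-2o_{4p}$ and $C=o_p+o_{2p}+3o_{4p}-1$. Then $A_p,B\geq-1$ because $m_p,m_{2p}\geq0$, and
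\[
m_1=\frac{4(p-A_p)}{p^2-1},\qquad m_2=\frac{2(p-B)}{p^2-1},\qquad m_4=\frac{2(p-po_8-C)}{p^2-1}.
\]
For $p=3$ we need $A_3=\pm1$ and $B\in\{-1,3\}$, and $m_4$ leaves $(o_3,o_6,o_{12},o_8)=(1,0,1,0)$ and $(0,1,0,1)$. For $p=5$ we need $A_5=-1$ and $B=5$, and we find $(o_5,o_{10},o_{20},o_8)=(1,2,1,0)$. We obtain $4$ shapes.

\emph{$N=18$.} Here $o_3=0$ and $3m_3=5-2o_2-2o_9-7o_6$. So $o_6=0$ and $o_2+o_9=1$. We obtain $2$ shapes.

\emph{$N=36$.} By A and B we have $o_3=0$ and $o_2=o_6\in\{0,1/2\}$. Since $m_3+m_9/2=1-4o_2$, both vanish. Then $3m_3=2-A_9$ and $3m_9=2+2A_9$ give $A_9=-1$, so $B_9\geq2$. Now $6m_6=2-2o_4-7o_{12}-B_9$ gives $o_4=o_{12}=0$, and then $m_2=1/2$.

\emph{$N=48$.} The argument for $N=16$, applied to the numbers $2m_d+m_{3d}$, gives $o_2=o_4=o_8=0$. The conditions on $m_d$ and $m_{3d}$ for $d=1,2,4$ then give
\[
o_3-o_6=-1,\qquad o_3+3o_6-4o_{12}=3,\qquad o_3+o_6+6o_{12}-2o_{24}=3.
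\]
So $o_{24}=4o_3-1$ is $-1$ or $3$, which contradicts $o_{24}\geq0$ or C.

\emph{$N=60$.} As $\varphi(60)=16$, we have $m_1=1$ and $m_3=m_5=m_{15}=0$. This means that $A_1=A_{15}=1$ and $A_3=A_5=-1$. By C it follows that $B_1\leq1$, $B_3,B_5\geq2$ and $B_{15}=0$. So $48m_2=15B_1-5B_3-3B_5+B_{15}<0$.

The $16+6+7+4+2$ remaining vectors $(o_c)$ give the shapes in the tables. In Table \ref{tab1} the level $N$ is the largest $d$ with $b_d\neq0$.
\end{proof}

\section{Algebras from Conway's group}
Let $h\in\Co_0$ have one of the shapes in Table \ref{tab1}. Such an element exists, and its shape determines $\langle h\rangle$ up to conjugacy (see \cite{Kondo}). Let $\Lambda_0$ be its fixed lattice in the Leech lattice. Then $K=\II_{1,1}\oplus\Lambda_0$ is its fixed lattice in $\II_{25,1}$.

The centralizer $W$ of $h$ in the reflection group of $\II_{25,1}$ acts on $K$ as a reflection group. Its simple roots $r$, normalized by $(\rho,r)=-Q(r)$, lie in $K$, and the vectors $r/Q(r)\in K'$ are projections of simple roots of $\II_{25,1}$. Those of height $1$ have the centres $\Lambda_0$. The twisted denominator function of $h$ is \eqref{eq:sum} with $g=\eta_h$ (see \cite{Bor92}, Section 13). It is an automorphic product of singular weight. This was proved for squarefree level by Scheithauer \cite{Sch06} and for all $h$ by Wang and Williams \cite{WW22}. For the shapes in Table \ref{tab1} all $m_j$ are nonnegative and $m_1>0$. So we have a singular generalized Kac-Moody algebra whose Weyl vector is a root.

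\begin{lemma}\label{lem:Conway}
Every rootless lattice in the genus of $\Lambda_0$ is isomorphic to $\Lambda_0$. If $O(K)^+$ is the group of isometries of $K$ preserving the halves of the light cone, then $O(K)^+\rho=W\rho$.
\end{lemma}
\begin{proof}
Let $\Lambda_1$ be such a lattice. Then $K=H\oplus\Lambda_1$ with $H\cong\II_{1,1}$. The complement of $H$ in $\II_{25,1}$ is a Niemeier lattice on which $h$ acts with fixed lattice $\Lambda_1$. Suppose that it has roots. None of them is orthogonal to $\Lambda_1$, because $K^\perp$ lies in the Leech lattice. So $h$ preserves a Weyl chamber and permutes its $24$ simple roots. As $h$ has positive trace, it fixes one of them. This is impossible.

The Niemeier lattice is therefore the Leech lattice, and $\Lambda_1$ is the fixed lattice of an element with the same shape as $h$. This proves the first claim. Now let $\gamma\in O(K)^+$ and $H=\gamma\II_{1,1}$. By Conway's theorem (see \cite{CS}, Chapter 27) we have $\gamma\rho=w\rho$ for a unique $w$ in the reflection group of $\II_{25,1}$. By uniqueness $w$ commutes with $h$.
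\end{proof}

\section{Four further algebras}
We first give a criterion for a form to be special. Let $F$ be any form of singular weight with an expansion \eqref{eq:FJ}. Let $\delta\in\SL_2(\Z)$ and suppose that $g|\delta$ is a series in $q^a$ of order $a>0$. To a pair $(t,x)$ we attach the vector and the ball
\[
r=(tQ(x)-a,tx,t),\qquad\{y\in\Lambda_\R:Q(y-x)\leq a/t\},
\]
and we call $a/t$ the size of the ball. We say that the cusp $\delta\infty$ is \emph{covered} if there is a discrete periodic family of pairs with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each $r$ is the normal vector of an affine mirror of $F|\delta$.
\item $(\lambda,r)\in Q(r)\Z$ for all exponents $\lambda$ of $F|\delta$, and $(r,r')\leq0$ for $r\neq r'$.
\item The balls cover $\Lambda_\R$.
\end{enumerate}
This is modelled on Conway's description of the reflection group of $\II_{25,1}$.

\begin{lemma}\label{lem:covered}
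Suppose that $\delta\infty$ is covered, and let $W_\delta$ be generated by the reflections in the vectors $r$. Then every exponent of $F|\delta$ is $W_\delta$-conjugate to an exponent of $g|\delta$. Moreover, every ray in the open cone has a conical neighbourhood such that all zeros $Z$ of $F|\delta$ with $\operatorname{Im}Z$ far out in this neighbourhood lie on mirrors.
\end{lemma}
\begin{proof}
An exponent $\lambda$ of positive height is a multiple of some $(Q(y),y,1)$, and $y$ lies in a ball. If $y$ were on its boundary, then $(\lambda,r)=0$, and the coefficient at $\lambda$ would vanish by Theorem \ref{thm:WW}. So $(\lambda,r)>0$ and the reflection lowers the height of $\lambda$. The first claim follows by induction.

By (ii) the coroot translations fix $F|\delta$. So for each $r$ all components of some set $\{e^r=\text{const}\}$ are mirrors. We may assume that the given ray $\R_{>0}Y$ lies in the closed fundamental chamber. Its stabilizer $W_Y$ is a finite Weyl group with linearly independent simple roots $r$, and after a real translation their mirrors are given by $e^r=1$. The exponents that are minimal on $Y$ form the orbit of $(a,0,0)$ under $W_Y$. By Weyl's denominator formula their terms add up to a multiple of $q^a\prod(1-e^\alpha)$, where $\alpha$ runs over the positive roots of $W_Y$. The sum over any other orbit is divisible by this product by Weyl's character formula. So the quotient of $F|\delta$ by the product tends to a nonzero constant near the ray.
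\end{proof}

\begin{lemma}\label{lem:special}
Let $F$ be a form of singular weight given by \eqref{eq:sum}. Suppose that $g$ has no zeros on $\H$ and that the last assertion of Lemma \ref{lem:covered} holds at every cusp where $g$ vanishes. Then $F$ is special.
\end{lemma}
\begin{proof}
Let $E$ be the union of the components of the divisor that are not mirrors. For $x,y\in\Lambda_\R$ consider the slice
\[
\H\times\H\ni(\tau,\sigma')\longmapsto(\tau,\ x\tau+y,\ \sigma'+Q(x)\tau).
\]
For rational $x,y$ the restriction of $F$ is a modular form in both variables that tends to $g(\tau)$ as $\sigma'\to i\infty$. So $E$ cuts out an algebraic curve on a product of two modular curves. A component on which $\sigma'$ is not constant reaches $\sigma'=i\infty$, and it can only do so over a cusp where $g$ vanishes. In the coordinates of this cusp $\operatorname{Im}\sigma'/\operatorname{Im}\tau$ has a positive limit along each branch, by the Puiseux expansion. This contradicts the hypothesis. So $\sigma'$ is constant on every component.

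Suppose that $Z$ is a smooth point of $E$, and let $x,y$ define the real slice through $Z$. Either $E$ contains this slice, or all nearby rational slices meet $E$ near $Z$. In both cases $E$ contains the line through $Z$ with direction $(1,x,Q(x))$. This direction is the image of the isotropic direction $(0,0,1)$, which corresponds to $\rho$, under the reflection in $(\operatorname{Im}Z)^\perp$. Since $E$ is invariant under $W$, its tangent space contains the images of all $w\rho$. These span the whole space, which is absurd. So $E$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\Lambda$ be $\cO$ with the form $Q=s\nu$. It has level $N/2$. Let $F(Z)=\Phi(Z)-2^k\Phi(2Z)$.

\emph{Symmetries.} Write $|\cO^*|\Phi=\Theta_1-\Theta_2$ according to \eqref{eq:Phi}. The $\Theta_i$ are the theta series of the lattices $\cO\oplus\sqrt s\cO$ and $\sqrt s\cO\oplus\cO$ on the Hermitian or quaternionic half-space of degree $2$. So $\Phi$ and $F$ are automorphic forms of weight $k$ (see \cite{Krieg} and \cite{FH}).

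Let $K_1$ and $K_2$ be the sublattices of $K$ defined by $s\mid t$ and $s\mid j$. All one-sided ideals of $\cO$ are principal. Hence the coefficient of $\Theta_i$ at $m$ times a primitive isotropic vector of $K_i$ in the positive cone is the number of elements of norm $m$ in $\cO$. The $K_i$ correspond to the two isotropic lines in the hyperbolic plane $K/(K\cap sK')$ over $\Z/s\Z$. So $O(K)^+$ permutes the $\Theta_i$ and preserves $\Phi$ up to sign. If $r\in K\cap Q(r)K'$ and $Q(r)>0$ is prime to $s$, then the reflection in $r$ exchanges the two lines. For these $r$ all components of $\{e^r=1\}$ are mirrors of $\Phi$ and of $F$.

The form $\Phi$ transforms with $\chi$ under $\Gamma_0(N/2)$, and $F$ under $\Gamma_0(N)$. Apply an Atkin-Lehner matrix of level $N/2$ in both variables $\tau$ and $\sigma$. By the theta transformation formula this replaces each of the two lattices by a rescaled partial dual. The latter is again one of the two lattices, up to right multiplication by an element of norm $1$. So the $\Theta_i$ are permuted up to constants, and the two constants agree by the symmetry $\tau\leftrightarrow\sigma$.

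Now let $A$ be an Atkin-Lehner matrix of level $N$ with even determinant, and let $\iota_A$ be the reflection in $(A,0)$. On $z=0$ it acts by $(\tau,\sigma)\mapsto(A^{-1}\sigma,A\tau)$. The maps $\tau\mapsto2A^{\pm1}\tau$ are Atkin-Lehner transformations of level $N/2$. It follows that
\begin{equation}\label{eq:AL}
2^k\Phi(2Z)=\pm\Phi|\iota_A .
\end{equation}

The constant Fourier-Jacobi coefficient of $\Phi$ is $g_0=(\theta_\cO(\tau)-\theta_\cO(s\tau))/|\cO^*|$, and that of $F$ is $g=g_0(\tau)-2^kg_0(2\tau)$. In the four cases $g$ begins
\[
q-3q^2+3q^3-3q^4,\qquad q-q^2-q^3-q^4,\qquad q-q^2-q^4+q^5+0q^6,\qquad q-2q^2+q^3+0q^4 .
\]
By the valence formula it is the eta quotient of Table \ref{tab2}. So $g$ vanishes at the cusps $1/c$ with $c$ in
\[
\{1,3,6,12\},\qquad\{1,3,12,24\},\qquad\{1,5,10,20,40\},\qquad\{1,6,8,24\}.
\]
At those with $(c,N/c)=1$ we have $a=c/N$. Put $\Lambda_c=\Lambda+c\Lambda'$. Since $F$ is invariant under the Heisenberg transformations $z\mapsto z+x\tau+y$ with $x\in\Lambda$ and $y\in\Lambda'$, the exponents of $F|\delta$ lie in $a\Z\oplus\Lambda_c\oplus\Z$. The set of balls belonging to mirrors is invariant under $\Lambda_c\rtimes O(\Lambda)$.

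\emph{The families.} We use the orbits of $(t,x)=(1,0)$ and of the following pairs. In the first row $\mathbf j$ is the usual quaternion.
\[
\begin{array}{c|l|c|l}
(\cO,s)&\text{cusp }\infty&c&\text{cusp }1/c\\ \hline
(\cH,3)&(2,\frac{1+i}2)&3&(2,\frac{1+i}4),\ (3,\frac13),\ (4,\frac{1+i+\mathbf j}4)\\
(\Z[i],3)&(2,\frac{1+i}2)&3&(2,\frac14),\ (3,\frac{1+i}6)\\
(\Z[i],5)&(2,\frac{1+i}2),\ (4,\frac12)&5&(2,\frac14),\ (4,\frac{1+i}8),\ (5,\frac{1+i}5),\ (8,\frac{2+i}8)\\
(\Z[\omega],4)&(3,\frac1{\sqrt{-3}})&8&(3,\frac13)
\end{array}
\]
Condition (ii) holds because $(x,\Lambda_c)\subset a\Z$, $Q(x)\in a/t+a\Z$ and $Q(x-x')\geq a/t+a/t'$. By convexity, (iii) only has to be tested at the vertices of the cells that the radical hyperplanes cut out of an alcove of $\Lambda_c\rtimes O(\Lambda)$. For $k=1$ the alcove is a triangle and there are at most five discs. For $\cH$ the alcove is similar to the simplex
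\[
y_2\geq y_3\geq y_4\geq0,\qquad y_2+y_3+y_4\leq y_1\leq\tfrac12 .
\]
The two coverings are then the inequalities
\[
|y|^2\leq\max\big(\tfrac13,\ y_1+y_2-\tfrac13\big),\qquad
|y|^2\leq\max\big(\tfrac16,\ y_1-\tfrac16,\ \tfrac23(y_1+y_2)-\tfrac16,\ y_1+\tfrac12(y_2+y_3)-\tfrac13\big).
\]
In every case the test is passed. It remains to verify (i) and to treat the other cusps.

\emph{The cusp $\infty$.} Here (i) was shown above. By Lemma \ref{lem:covered} both $\Phi$ and $F$ have the form \eqref{eq:sum} with the same group $W$. For $F$ the $m_j$ are nonnegative and $m_1>0$. So $F$ is the denominator function of the algebra with real simple roots $r$ and imaginary simple roots $j\rho$ of multiplicity $m_j$. Since $O(K)^+$ permutes the primitive exponents of $\Phi$, we also get
\begin{equation}\label{eq:orbit}
O(K)^+\rho=W\rho .
\end{equation}

\emph{The cusp $0$.} Let $\iota=\iota_A$ for $A=\sm0{-1}N0$. This reflection fixes the cusp, where $g$ vanishes and $g_0$ does not. So the sign in \eqref{eq:AL} is $+$ and $F|\iota=-F$. This gives the balls with $t=1$ around the points of $\Lambda'$. They cover, because $\Lambda'(N)$ is $\cO$ with the form $2\nu$.

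\emph{The cusps equivalent to $\infty$.} In the first three cases let $f=2,2,4$ respectively. The shape of $g$ shows that $g|S\in q^{1/N}\C[[q^{f/N}]]$. By Lemma \ref{lem:covered} the differences of the exponents of $F|S$ lie in the lattice generated by $(f/N,0,0)$ and the vectors $(Q(y)-1/N,y,1)$ with $y\in\Lambda'$. Choose $z_0$ with $(y,z_0)\equiv NQ(y)/f\bmod1$ on $\Lambda'$. Then the translation by $(N/f,z_0,1/f)$ multiplies $F|S$ by a constant.

Hence every element of $\Gamma_0(N/f)$ lifts to an element of the rational Jacobi group that multiplies $F$ by a constant. This reduces the cusps $1/c$ with $(N/f)\mid c$ to $\infty$. Moreover,
\begin{equation}\label{eq:extra}
\text{each $\gamma\in\Gamma_0(N/2)\setminus\Gamma_0(N)$, combined with $\sigma\mapsto\sigma+\tfrac12$, multiplies $F$ by a constant.}
\end{equation}

\emph{The cusp $1/6$ for $\Z[\omega]$.} Here all exponents of $\Phi$ have $j+t$ odd. So the translation by $(\frac12,0,\frac12)$ takes $-F$ to $F^+=\Phi(Z)+2\Phi(2Z)$, and we may consider $F^+$ at the cusp $1/3$ instead. There $g_0$ does not vanish. As at the cusp $0$, equation \eqref{eq:AL} with $\det A=8$ gives the balls with $t=1$. They cover, because $\Lambda_3(8)$ is $\cO$ with the form $2\nu$.

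\emph{The cusp $1/c$ in the table.} Let $(A,\ell)$ be a mirror of $F$ such that the bottom row of $A$ is $e(c',d')$ with $(c',d')=1$ and $(c',N)=c$. After applying $\Gamma_0(N)$ it gives a ball at $1/c$ with centre $\pm\ell/e$ and size $Q(A,\ell)/e^2$. The mirrors at $\infty$ belonging to $r=(j,\ell,t)$ are $\big(\sm{-j}\beta0t,\ell\big)$ with $\beta\in\Z$. The reflection $\iota$ sends $\sm\alpha\beta{c'}{d'}$ to $\sm\alpha{c'/N}{N\beta}{d'}$. We obtain all balls in the table as follows.
\begin{itemize}
\item Applying $\iota$ to the mirror of $r$ with $\beta=1$ gives the bottom row $(N,t)$. For $\cH$ the vector $r=(2,1+i+\mathbf j,4)$ gives the ball of size $a/4$. For $(\Z[i],5)$ the vectors $(6,3+i,8)$ and $(3,2+i,8)$ give those of sizes $a/4$ and $a/8$. For $\Z[\omega]$ the vectors $(3,\sqrt{-3},3)$ and $(1,1,3)$ give those of sizes $a$ and $a/3$, which finishes this case.
\item For $x\in\Lambda'$ the vector $\big(\sm0{NQ(x)-1}NN,Nx\big)$ defines a translate of the mirror of $\iota$. Its image under $\iota$ has bottom row $N(NQ(x)-1,1)$. This gives the balls of size $a/c$.
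\item Apply \eqref{eq:extra} with $\gamma=\sm10{N/2}1$ to a mirror of $r$ and then exchange $\tau$ and $\sigma$. The bottom row becomes $(tN/2,\ j-(t+2\beta)N/4)$. For $r=(2,1+i,2)$ in the first case and $r=(2,1,1)$ in the second, both with $\beta=0$, this is $(12,-4)$, and we get the balls of size $a/2$. In the third case $r=(4,2,4)$ and $\beta=-1$ give the ball with centre $1/8$ and size $1/64$. Its inversion in the ball $(1,0)$ of the next item is the ball $(2,\frac14)$.
\item By \eqref{eq:AL} with $\det A=N/c$, the reflection in some hyperplane $\sigma=a\tau+\theta$ preserves $F|\delta$ up to sign. By \eqref{eq:extra} the translation by $(1/2a,0,1/2)$ changes the sign of $F|\delta$. So $\sigma=a\tau+\theta$ or $\sigma=a\tau+\theta+1/2$ is a mirror. This gives the ball $(1,0)$.
\end{itemize}
All cusps where $g$ vanishes have now been treated, and $F$ is special by Lemma \ref{lem:special}.
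\end{proof}

\section{Uniqueness}
Let $G$ again be a singular algebra whose Weyl vector is a root. By Proposition \ref{prop:list} one of the $35$ algebras just constructed has the same function $g$. We denote it by $G_0$ and mark its data with a subscript $0$.

\begin{proposition}\label{prop:same}
The lattices $\Lambda$ and $\Lambda_0$ are isomorphic.
\end{proposition}
\begin{proof}
They have the same determinant by Proposition \ref{prop:eta}. If $k=1$, then one of the rootless even lattices $\Lambda$ and $\Lambda'(N)$ has determinant $12$, $15$, $16$, $20$, $23$, $24$ or $28$. By reduction theory there is only one such binary lattice for each of these determinants. For $1^32^{-3}3^{-1}6^5$ the lattice $\Lambda'(12)$ has determinant $64$. So it is $D_4(2)$, the unique densest lattice packing in dimension $4$.

The remaining shapes are those in Table \ref{tab1} with $k\geq2$. By Lemma \ref{lem:Conway} it suffices to show that the two lattices are in the same genus.

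We first show that $\vartheta=\theta_\Lambda(\tau,0)-\theta_{\Lambda_0}(\tau,0)$ is zero. It lies in $M_k(\Gamma_0(N),\chi)$ and has order at least $2$ at $\infty$ and at $0$. The right side of \eqref{eq:val} is $1$ for $N=1$ and at most $4$ in all cases. So if $\vartheta\neq0$, then it equals $4$ and $\vartheta$ has no other zeros. In particular there are no irregular cusps. This leaves the shapes
\[
1^22^23^26^2,\qquad1^22^{-2}3^24^26^{-2}12^2,\qquad1^12^17^114^1,\qquad1^13^15^115^1 .
\]
Let $p$ be the largest prime factor of $N$ and $c=N/p$. Then $o_c=1$. At the cusp $1/c$ the series $\theta_\Lambda(\tau,z)$ is supported on the lattice $\Lambda+c\Lambda'$, and likewise for $\Lambda_0$. By Lemma \ref{lem:cusp}(3) the expansion of $\vartheta$ there has no linear term in the local parameter. On the other hand, $\vartheta$ is a multiple of the eta quotient with divisor $2(\infty)+2(0)$, where rational exponents are allowed. By \eqref{eq:ord} the exponent of $\eta(p\tau)$ in it is negative, and this factor produces a linear term at $1/c$. Hence $\vartheta=0$.

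The values of the theta series at the cusps are Gauss sums. They determine the lattice over $\Z_p$ for odd $p$. They also detect the odd $2$-adic Jordan components, and they determine the lattice over $\Z_2$ if there are none. There are none if $4\nmid N$. There are also none for the three shapes with $4\mid N$ and no irregular cusps, where $\Lambda_0$ is $E_8(2)$, $D_4(2)$ or $A_2(2)\oplus A_2(2)$ (see \cite{HL}).

Four shapes with irregular cusps remain, with $N=4,8,12,12$. The theta series vanishes at these cusps, so the Jordan component of scale $2$ is odd, and for $N=8$ so is that of scale $4$. The other two $2$-adic components are even. The nonzero coefficients of $\theta_\Lambda(\tau,z)$ at $1/c$ have absolute value $(|D_c|/|D|)^{1/2}$, where $D_c$ is the $c$-torsion of $D=\Lambda'/\Lambda$. So by Lemma \ref{lem:cusp}(1) the ranks of all components are determined by $g$. For $N=8$ they are $2,1,1,2$.

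An even component adjacent to an odd one can be made hyperbolic (see \cite{Nik}, Proposition 1.8.2). What remains is a rescaled odd unimodular lattice or, for $N=8$, a rescaled norm form of the maximal order in a ramified quadratic extension of $\Q_2$. Both are determined by their rational classes. These agree for $\Lambda$ and $\Lambda_0$ by Hilbert reciprocity and Witt cancellation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The $35$ algebras exist by Sections 6 and 7, and they are distinguished by $g$. We have to show that $G=G_0$. By Proposition \ref{prop:same} we can assume that $\Lambda=\Lambda_0$. Then $G$ and $G_0$ have the same simple roots of height at most $1$. Put $K=\Z\oplus\Lambda\oplus\Z$. The simple roots of $G_0$ lie in $K$, and $O(K)^+\rho=W_0\rho$ by Lemma \ref{lem:Conway} and \eqref{eq:orbit}.

Suppose that $t>1$ is the smallest height for which the sets $X$ and $X_0$ of centres of simple roots differ. Apart from the exponents $\rho+r$ with $r$ simple of height $t$, the terms of height $t$ in \eqref{eq:sum} only involve simple roots of smaller height. So the coefficient of $F-F_0$ at $t(Q(x),x,1)$ is
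\[
\phi(x)=\begin{cases}1&\text{if }x\in X_0\setminus X,\\-1&\text{if }x\in X\setminus X_0,\\0&\text{otherwise.}\end{cases}
\]

We claim that if $t\in\Z$, then every $x\in X$ with $tx\in\Lambda$ lies in $X_0$. Let $r$ be the corresponding simple root of $G$. The lattice $K$ is generated by $\rho$ and the simple roots of height $1$. So the integrality conditions on the simple roots give $r/t\in K'$ and then $r\in K$. Hence the reflection in $r$ lies in $O(K)^+$, and $\rho+r\in W_0\rho$. There is therefore a simple root $r_0$ of $G_0$ with $(\rho+r,r_0)>0$. If its height were less than $t$, then it would be simple for $G$ and $(\rho+r,r_0)$ would be negative. The reflection in $r_0$ subtracts a positive multiple of $r_0$ from $\rho+r$, and the result lies in $W_0\rho$. So this result has height $0$ and equals $\rho$, and $r=r_0$. This proves the claim.

Let $y\in\Lambda'$. By Lemma \ref{lem:cusp}(1) the forms $F|S$ and $F_0|S$ have a common mirror whose reflection maps the ray of $\rho$ to the ray of $(Q(y),y,1)$. Their difference has no exponents on the first ray, so it has none on the second. By Poisson summation this means that
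\[
\sum_{x\bmod P}\phi(x)\,e(t(x,y))=0\qquad\text{for all }y\in\Lambda',
\]
where $P$ is a period lattice of $\phi$ with $tP\subset\Lambda$. Averaging over $y$ shows that the sum of $\phi(x)$ over the $x$ with $tx\in\Lambda$ vanishes. If $t\in\Z$, then by the claim this sum counts the classes in $X_0\setminus X$. If $t\notin\Z$, then $X_0$ is empty. In both cases $X_0\subset X$. The equation for $y=0$ now gives $X=X_0$, a contradiction.
\end{proof}

\end{document}
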